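\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bh}{\mathbf h}
\newcommand{\bm}{\mathbf m}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}

\begin{document}
\title{The multiplication table problem for polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\in\ZZ[x_1,x_2]$ and let $M_f(N)$ be the number of distinct values of $f$ at integers $1\le x_1,x_2\le N$. We determine all $f$ for which
\[
M_f(N)=o(N^2).
\]
They are the polynomials in a linear polynomial, or in a quadratic one whose leading form has non-zero discriminant. For all others $M_f(N)\gg N^2$, and we obtain an asymptotic formula for every non-composite $f$ of degree at least $3$. This extends the theorem of Erd\H{o}s and Mahler from binary forms to polynomials, with no assumption of non-singularity.
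\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\noindent The question studied here goes back to the observation of Erd\H{o}s \cite{Er} that the $N\times N$ multiplication table has only $o(N^2)$ distinct entries. Their order of magnitude was found by Ford \cite{Fo}. For $f\in\ZZ[x_1,x_2]$ put
\[
M_f(N)=\card\{f(x_1,x_2):x_1,x_2\in\ZZ,\ 1\le x_1,x_2\le N\}.
\]
By the theorem of Bernays \cite{Be}, irreducible quadratic forms share with $x_1x_2$ the property that $M_f(N)=o(N^2)$. Which other polynomials do?

Call $f$ \emph{composite} if $f=\phi(g)$ with $g\in\CC[x_1,x_2]$, $\phi\in\CC[t]$ and $\deg\phi\ge2$. Every non-constant $f\in\ZZ[x_1,x_2]$ can be written as $\phi(g)$ with $\phi\in\mathbb Q[t]$ and $g\in\ZZ[x_1,x_2]$ non-composite, and $g$ is unique up to replacement by $\alpha g+\beta$ (see \cite{BDN}). Our main result answers the question completely.

\begin{theorem}\label{thm:main}
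Suppose that $f\in\ZZ[x_1,x_2]$ is non-constant, and write $f=\phi(g)$ as above. If $g$ is linear, or is quadratic with a leading form of non-zero discriminant, then $M_f(N)=o(N^2)$. In every other case
\[
M_f(N)\gg N^2.
\]
\end{theorem}

Thus the phenomenon found by Erd\H{o}s has no analogue in higher degree, even for such polynomials as $x_1^2x_2$ and $x_1x_2(x_1+x_2+1)$. The use of intervals matters. Pohoata \cite{Po} has recently disproved the conjecture of Elekes that polynomials which are neither additive nor multiplicative take nearly $N^2$ values on arbitrary $N\times N$ grids.

In degree at least $3$ we can be more precise. Let $\Aut f$ be the group of complex affine maps $\gamma$ with $f\circ\gamma=f$. Call $f$ a \emph{monomial} if
\begin{equation}\label{eq:mono}
f=c\,\ell_1^a\ell_2^b+c',
\end{equation}
where $c\ne0$, the integers $a>b\ge1$ are coprime, and $\ell_1,\ell_2$ are polynomials of degree $1$ with independent linear parts.

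\begin{theorem}\label{thm:asym}
Suppose that $f\in\ZZ[x_1,x_2]$ is non-composite of degree $d\ge3$, and that $\mathcal A\subset\mathbb R^2$ is a bounded semi-algebraic set of positive area. Then there is a $C>0$ such that, as $N\to\infty$,
\[
\card f(\ZZ^2\cap N\mathcal A)\sim CN^2.
\]
If $f$ is not a monomial, then the error is $O(N^{2-1/250})$. If in addition the identity is the only rational element of $\Aut f$, then $C$ is the area of $\mathcal A$.
\end{theorem}

\begin{corollary}\label{cor}
Let $f\in\ZZ[x_1,x_2]$ have degree $d$, and let $R_f(Z)$ be the number of integers in $f(\ZZ^2)\cap[-Z,Z]$. If $f$ is not a polynomial in a polynomial of degree at most $2$, then $R_f(Z)\gg Z^{2/d}$ for large $Z$. If $f$ is non-composite, $d\ge3$ and the leading form of $f$ is positive definite, then for some $C>0$
\[
R_f(Z)=CZ^{2/d}+O\big(Z^{2/d-1/(250d)}\big).
\]
\end{corollary}

For irreducible binary \emph{forms} the lower bound is due to Erd\H{o}s and Mahler \cite{EM}. Asymptotic formul\ae\ for forms began with Hooley \cite{Ho}, and Stewart and Xiao \cite{SX}, building on Heath-Brown \cite{HB}, obtained one for every form of degree $d\ge3$ and non-zero discriminant. Among inhomogeneous polynomials, those of the shape $p(x_1)+p(x_2)$ have been treated by Wooley \cite{Wo}, Browning \cite{Br1,Br2}, and Browning and Heath-Brown \cite{BH}. We know of no earlier treatment of a general polynomial, even in degree $3$.

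These results rest on a bound for equal values. Let $W_f\subset\CC^4$ be defined by
\begin{equation}\label{eq:eq}
f(\bx)=f(\by).
\end{equation}

\begin{theorem}\label{thm:pauc}
Suppose that $f\in\ZZ[x_1,x_2]$ is non-composite of degree $d\ge3$. Then the number of solutions of \eqref{eq:eq} in $\ZZ^4\cap[-N,N]^4$ which do not lie on a plane contained in $W_f$ is $O(N^{2-1/250})$.
\end{theorem}

Bounds of dimension growth type, such as those in \cite{Sa2}, or Theorem 1.1 of Kowalski and Vaughan \cite{KV} for cubic forms, are of size $N^{2+\varepsilon}$ at best. They cannot distinguish $f$ from $x_1x_2$. Nor is there in general a projective surface to which the problem descends, as there is for forms. One can cut $W_f$ into affine surfaces and use Salberger's method \cite{Sa2}, but that leads to the exponent $1+2/\sqrt d$, which is of no use when $d\le4$. We therefore work on the threefold itself.

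\begin{theorem}\label{thm:three}
Suppose that $W\subset\CC^n$ is irreducible of dimension $3$ and degree $d\ge4$, and that $B\ge2$. Then all but $O_{n,d}(B^{1.981})$ of the integer points of $W$ in $[-B,B]^n$ lie on a plane in $W$, or on a line in $W$ having a direction vector $\bv\in\ZZ^n$ with $|\bv|\le2B^{0.325}$.
\end{theorem}

The proof uses the determinant method of Bombieri and Pila \cite{BP} in Heath-Brown's $p$-adic form \cite{HB}. The idea of comparing the auxiliary varieties of different moduli is Salberger's \cite{Sa2}, and we organise the comparison by means of Ramsey's theorem. The use of extra vanishing along a tangent plane, which we need for quadrics, is also found in his work \cite{Sa1}. When $f$ is cubic we take differences, as in \cite{KV}. For most differences an additional variable then raises the degree of the threefold to $4$, and the others are handled by counting points on conics. We have not tried to optimise the exponents.

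Throughout, $\varepsilon$ is an arbitrary positive number and $|\cdot|$ is the maximum norm. Implicit constants may depend on $\varepsilon$, $f$ and $\mathcal A$, and $N$ and $B$ are large. The degree of a Zariski closed set is the sum of the degrees of its components. For such a set $Y\subset\CC^n$ we write $Y(B)=Y\cap\ZZ^n\cap[-B,B]^n$. Finally, $F$ is the leading form of $f$ and $\partial_{\bv}$ is the derivative along $\bv$.

\section{Lemmata}

\noindent We quote three results. They are, respectively, the theorem of Pila \cite{Pi}, cases (i) and (iii) of Lemma 2.4 of \cite{KV}, and a theorem of B. Segre \cite{Se} (see also \cite{Ro}).

\begin{lemma}\label{lem:pila}
If $Y\subset\CC^n$ is irreducible of dimension $r\ge1$ and degree $e$, then $\card Y(B)\ll_{n,e,\varepsilon}B^{r-1+1/e+\varepsilon}$.
\end{lemma}

\begin{lemma}\label{lem:conic}
A non-singular affine plane conic with integer coefficients in $[-Q,Q]$, whose quadratic part has non-zero discriminant, has $O_\varepsilon((BQ)^\varepsilon)$ integer points in $[-B,B]^2$.
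\end{lemma}

\begin{lemma}\label{lem:segre}
An irreducible complex projective threefold which contains a family of lines of dimension at least $3$ is a linear space, or a quadric, or is swept out by a one-parameter family of planes.
\end{lemma}

In the next two lemmata $f\in\ZZ[x_1,x_2]$ is non-composite of degree $d\ge3$. By the Bertini--Krull theorem (see \cite{BDN}), $f-T$ is irreducible over any algebraically closed field containing $\CC(T)$, and $f-c$ is irreducible for all but finitely many $c\in\CC$. On taking $T=f(\by)$ we see that $f(\bx)-f(\by)$ is irreducible, so that $W_f$ is an irreducible threefold of degree $d$.

\begin{lemma}\label{lem:planes}
Every plane in $W_f$ is either the graph of an element of $\Aut f$ or the product of two lines on which $f$ is constant. There are only finitely many such lines. If $f$ is not a monomial, then $\Aut f$ is finite.
\end{lemma}

\begin{proof}
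An affine map $\gamma$ with $f\circ\gamma=f$ is invertible, since $f$ is not a polynomial in a linear form. So a plane which projects onto the $\bx$-plane or the $\by$-plane is the graph of an element of $\Aut f$. Any other plane is a product of two lines, and $f$ is constant on each. Such a line is a component of one of the finitely many reducible fibres of $f$.

If the algebraic group $\Aut f$ is infinite, then it contains a copy of $\mathbb G_a$ or $\mathbb G_m$. A general orbit of this subgroup is dense in an irreducible fibre of $f$, which has degree $d\ge3$. Now $\mathbb G_a$ acts by unipotent $3\times3$ matrices, so its orbits have degree at most $2$, and this case is impossible. An action of $\mathbb G_m$ is diagonal in suitable affine coordinates $\ell_1,\ell_2$, and its invariants are then polynomials in a single $\ell_1^a\ell_2^b$ with $(a,b)=1$. As $f$ is non-composite of degree at least $3$, it has the shape \eqref{eq:mono}.
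\end{proof}

Call a line in $W_f$ \emph{short} if it has a direction vector $\bv\in\ZZ^4$ with $|\bv|\le N^{0.33}$.

\begin{lemma}\label{lem:lines}
Suppose that $f$ is not a monomial, and that $\partial_{\bw}f$ is non-constant for every non-zero $\bw\in\ZZ^2$. Then the number of points of $W_f(N)$ which lie on a short line, but on no plane in $W_f$, is $O(N^{1.995+\varepsilon})$.
\end{lemma}

\begin{proof}
Put $V=N^{0.33}$. For primitive $\bv=(\bv_1,\bv_2)\in\ZZ^2\times\ZZ^2$ with $|\bv|\le V$, let $Z_{\bv}$ be the union of the lines in $W_f$ with direction $\bv$. This is closed of degree $O(1)$, and its components are invariant under translation along $\bv$. If $Z_{\bv}=W_f$, then $\partial_{\bv_1}f(\bx)-\partial_{\bv_2}f(\by)$ vanishes on $W_f$. Having degree less than $d$, it vanishes identically, and so both terms are constant, contrary to hypothesis. Hence $\dim Z_{\bv}\le2$.

The set $Z_{\bv}$ is empty unless $F(\bv_1)=F(\bv_2)$, and this has $O(R^3)$ solutions with $|\bv|\le R$. A line of direction $\bv$ contains $O(N/|\bv|)$ of our points. So the components of dimension $1$ contribute $O(NV^2)$ in all.

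Let $Y$ be a component of dimension $2$ which is not a plane. Choose $j$ so that the coordinate $v_j$ has modulus $|\bv|$. The map $\bz\mapsto(v_jz_i-v_iz_j)_{i\ne j}$ has kernel $\CC\bv$. It sends $Y$ onto an irreducible curve of degree at least $2$, and $Y(N)$ to integer points of size $O(N|\bv|)$. By Lemma \ref{lem:pila},
\[
\card Y(N)\ll(N|\bv|)^{1/2+\varepsilon}N/|\bv|.
\]
By Lemma \ref{lem:planes} there are only finitely many planes in $W_f$. Hence, by Lemma \ref{lem:segre}, every family of lines in $W_f$ has dimension at most $2$. The complex directions shared by infinitely many such lines therefore form a constructible subset of $\mathbb P^3$ of dimension at most $1$. Thus only $O(R^2)$ vectors with $|\bv|\le R$ have $\dim Z_{\bv}=2$, and their total contribution is $O(N^{3/2+\varepsilon}V^{3/2})$.
\end{proof}

The last lemma is the local determinant estimate. Apart from the case of quadrics it is essentially in \cite{HB}.

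\begin{lemma}\label{lem:det}
Let $Y\subset\CC^n$ be irreducible of dimension $r$ and degree $e\ge2$, where $1\le r<n$. Suppose that $\theta>e^{-1/r}$, or that $r=e=2$ and $\theta>2/3$. Then there are a proper closed subset $Y_0$ of $Y$ of degree $O(1)$, and non-zero integers $\Delta_Y(\bx)\ll B^{O(1)}$ for $\bx\in Y(B)\setminus Y_0$, with the following property. If $q\ge B^\theta$ is squarefree and coprime to $\Delta_Y(\bx)$, then the points of $Y(B)$ congruent to $\bx$ modulo $q$ lie in a proper closed subset of $Y$ of degree $O(1)$. The constants depend only on $n$, $e$ and $\theta$.
\end{lemma}

\begin{proof}
A general linear map $\pi:\CC^n\to\CC^{r+1}$ sends $Y$ onto a dense subset of an irreducible hypersurface $\Phi=0$ of degree $e$. The exceptional maps lie on a hypersurface of degree $O(1)$, so we can take $\pi$ to have integer entries of size $O(1)$ (compare \cite[\S3]{BHS}).

Consider the polynomials of degree at most $e$ which vanish on $\pi(Y(B))$. If one of them, $\Psi$, is not a multiple of $\Phi$, we take $Y_0=Y\cap\{\Psi\circ\pi=0\}$ and there is nothing more to prove. Otherwise, by Cramer's rule, we may suppose that $\Phi$ has integer coefficients of size $O(B^{O(1)})$. Let $Y_0$ be the subset of $Y$ on which $(\nabla\Phi)\circ\pi$ vanishes, and let $\Delta_Y(\bx)$ be a non-zero component of $\nabla\Phi(\pi\bx)$.

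Let $D$ be a large constant. Take the monomials of degree at most $D$ which are not divisible by the leading monomial of $\Phi$ in a graded ordering. They are linearly independent modulo $\Phi$. As $D\to\infty$, their number $m$ and the sum $\sigma$ of their degrees satisfy
\[
m\sim\frac{eD^r}{r!},\qquad\sigma\sim\frac r{r+1}Dm.
\]
Let $\mathcal D$ be the determinant of their values at the images under $\pi$ of any $m$ points of $Y(B)$ congruent to $\bx$ modulo $q$. Then $\mathcal D\ll_DB^\sigma$.

Let $p\mid q$. By the implicit function theorem over $\ZZ_p$, on the points in question each monomial is given by a power series with coefficients in $\ZZ_p$ in $r$ variables, all of which are divisible by $p$. On expanding $\mathcal D$ multilinearly we find that $p^\nu\mid\mathcal D$, where $\nu$ is the sum of the degrees of the $m$ lowest monomials in $r$ variables. Hence
\[
\nu\sim\frac r{r+1}(r!\,m)^{1/r}m\sim e^{1/r}\sigma.
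\]

When $r=e=2$ we can do better. Here $m=(D+1)^2$ and $\sigma\sim\frac23D^3$. After an invertible affine substitution over $\ZZ_p$ which moves $\pi\bx$ to the origin, we have $\Phi=u_3+Q(u_1,u_2,u_3)$ with $Q$ a quadratic form. At our points $p$ divides each $u_i$, and so $p^2\mid u_3$. In a monomial of degree less than $D$ we may replace a factor $u_3$ by $-Q$, and this raises the degree by one. Thus, modulo $\Phi$, every polynomial over $\ZZ_p$ of degree at most $D$ is a $\ZZ_p$-linear combination of the $m$ monomials
\[
u_1^iu_2^j\quad(i+j\le D),\qquad u_1^iu_2^ju_3^l\quad(l\ge1,\ i+j+l=D).
\]
Their values are divisible by $p^{i+j}$ and $p^{D+l}$ respectively. So $p^\nu\mid\mathcal D$ with
\[
\nu\sim\tfrac13D^3+\tfrac12D^3+\tfrac16D^3\sim\tfrac32\sigma.
\]

In either case $q^\nu\mid\mathcal D$, and $\theta\nu>\sigma$ for a suitable $D$. Therefore $\mathcal D=0$ once $B$ is large, and for bounded $B$ the lemma is trivial. It follows that a non-trivial combination $\Psi$ of our monomials vanishes at the images of all the points in the class. Since $\Phi\nmid\Psi$, the set $Y\cap\{\Psi\circ\pi=0\}$ is as required.
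\end{proof}

\section{Proof of Theorem \ref{thm:three}}

\noindent Let $S$ be the set of points of $W(B)$ which lie on none of the planes and lines in the theorem. Put
\[
\theta_3=0.63>4^{-1/3},\qquad\theta_1=\theta_2=0.675>2/3.
\]
If $Y\subset W$ is irreducible of dimension $r\ge1$ and meets $S$, then the conclusion of Lemma \ref{lem:det} holds for $Y$ with $\theta=\theta_r$. Indeed $Y$ is not a plane. If it is a line, then no two points of $Y(B)$ are congruent to a modulus $q\ge B^{0.675}$, so we may take $Y_0=\emptyset$ and $\Delta_Y=1$. We fix $Y_0$ and $\Delta_Y$ for each $Y$.

Let $L=10^4$. All primes in this section lie in $(B^{1/L},2B^{1/L}]$, and $q_I$ denotes the product of a set $I$ of them. Say that $T\subset S$ is \emph{$(r,s,E)$-covered} by a set $\mathcal P$ of primes if, for each $s$-element set $I\subset\mathcal P$ and each class $\mathbf a$ modulo $q_I$, the points of $T$ in that class lie in a closed set $Z(I,\mathbf a)\subset W$ of dimension at most $r$ and degree at most $E$. This property persists when $s$ is increased or $\mathcal P$ is replaced by a subset.

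\begin{lemma}\label{lem:desc}
Suppose that $1\le r\le3$ and $s\ge\theta_rL$. There is an $E'=E'(n,E,s)$ such that, for every $k>s$, the following holds with a suitable $K=K(n,E,s,k)$. If $T$ is $(r,s,E)$-covered by a set $\mathcal P$ of $K$ primes, then $T$ is a union of at most $\binom Kk$ sets, each of which is $(r-1,s+1,E')$-covered by $k$ of these primes.
\end{lemma}

\begin{proof}
We may suppose that every component of every $Z(I,\mathbf a)$ meets $S$. Let $E_1$ bound the degrees of the subsets supplied by Lemma \ref{lem:det} for varieties of degree at most $E$.

Given $J\subset\mathcal P$ with $s+1$ elements and a class $\mathbf b$ modulo $q_J$, let $\mathcal Y$ be the collection of all components of the sets $Z(I,\mathbf b)$ with $I\subset J$ and $\card I=s$. Define $Z'(J,\mathbf b)$ to be the union of
\begin{itemize}
\item[(a)] the members of $\mathcal Y$ of dimension less than $r$,
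\item[(b)] the intersections of two distinct members of $\mathcal Y$ of dimension $r$,
\item[(c)] the sets $Y_0$, for $Y\in\mathcal Y$ of dimension $r$,
\item[(d)] for each $Y\in\mathcal Y$ of dimension $r$, one proper closed subset of $Y$ of degree at most $E_1$ containing all points of $Y(B)$ in the class $\mathbf b$, if such a subset exists.
\end{itemize}
This has dimension at most $r-1$. By B\'ezout's inequality its degree is at most some $E'(n,E,s)$.

Fix $\bx\in T$, and call $J$ \emph{good} if $\bx\in Z'(J,\bx)$. Let $C=C(n,E)$ bound the number of our primes which can divide one of the integers $\Delta_Y(\bx)$. We claim that every $\mathcal Q\subset\mathcal P$ with $s+1+C$ elements contains a good $J$.

Suppose not. By (a) and (b), for each $s$-element set $I\subset\mathcal Q$ the point $\bx$ lies on exactly one component $Y_I$ of $Z(I,\bx)$, this has dimension $r$, and $Y_I=Y_{I'}$ whenever $\card(I\cup I')=s+1$. Any two $s$-element subsets of $\mathcal Q$ are joined by a chain of such steps, so all the $Y_I$ are equal, to $Y$ say. By (c) we have $\bx\notin Y_0$. Choose $J\subset\mathcal Q$ with $q_J$ coprime to $\Delta_Y(\bx)$. As $q_J\ge B^{\theta_r}$, the subset of $Y$ described in (d) exists, and it contains $\bx$. So $J$ is good, a contradiction.

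By Ramsey's theorem, if $K$ is large enough, there is therefore a $k$-element subset of $\mathcal P$ all of whose $(s+1)$-element subsets are good. We sort the points $\bx\in T$ according to this subset.
\end{proof}

Trivially $S$ is $(3,6300,d)$-covered by any set of primes. We apply Lemma \ref{lem:desc} three times, with
\[
(r,s)=(3,6300),\quad(2,6750),\quad(1,6751).
\]
The degree bounds do not depend on $k$. We may therefore determine them first, and then choose the three values of $k$ in reverse order, the last application having $k=6752$. Only $O(1)$ primes are needed, and they exist when $B$ is large. We conclude that $S$ is a union of $O(1)$ sets $T$, each of which is both $(2,6301,O(1))$-covered and $(0,6752,O(1))$-covered by a set $J$ of $6752$ primes.

The integer points of a closed set of dimension at most $r$ and degree $O(1)$ occupy $O(p^r)$ classes modulo any prime $p$. To see this, note that any $r+1$ coordinates of these points satisfy a non-trivial polynomial equation of degree $O(1)$, which may be taken to have coprime integer coefficients. Modulo $p$ these equations define a set of dimension at most $r$ and degree $O(1)$.

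Choose $I\subset J$ with $6301$ elements. Then $T$ occupies $O(q_I^3)$ classes modulo $q_I$. Within each of them it occupies $O((q_J/q_I)^2)$ classes modulo $q_J$, and each of those contains $O(1)$ points of $T$. Thus
\[
\card T\ll q_Iq_J^2\ll B^{(6301+2\cdot6752)/L}\le B^{1.981},
\]
and the theorem follows.

\section{Proof of Theorem \ref{thm:pauc}}

\noindent We count only solutions which lie on no plane in $W_f$. A unimodular change of variables is harmless, as it alters $N$ by a bounded factor. There are five cases, and in each we suppose that the earlier ones do not hold.

\medskip\noindent\textbf{Case 1.} \emph{$f$ is a monomial.} A solution with $f(\bx)\ne c'$ lies on the graph of an element of $\Aut f$ which multiplies $\ell_1$ and $\ell_2$ by constants. The others lie on products of the lines $\ell_i=0$. So there is nothing to count.

\medskip\noindent\textbf{Case 2.} \emph{$\partial_{\bw}f$ is constant for some non-zero $\bw\in\ZZ^2$.} We may suppose that $f=a(x_1)+cx_2$, where $\deg a=d$ and $c\ne0$. Then
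\begin{equation}\label{eq:cyl}
a(y_1)-a(x_1)=c(x_2-y_2)\ll N.
\end{equation}
After a rational translation $a$ has no term of degree $d-1$, and $x_1,y_1\in m^{-1}\ZZ$ for a fixed $m$. Let $R=\max(|x_1|,|y_1|)$ and let $C$ be a large constant. For each $x_1$ there are $O(N^{1/d})$ values of $y_1$ satisfying \eqref{eq:cyl}. Hence there are $O(N^{1/2+1/3+1})$ solutions with $R\le CN^{1/2}$.

If $R>CN^{1/2}$, then $y_1^d-x_1^d\ll R^{d-2}+N$, and so
\[
|y_1|-|x_1|\ll R^{-1}+NR^{-2}.
\]
This forces $y_1=\pm x_1$. When $y_1=x_1$ the solution is diagonal. When $y_1=-x_1$ consider $a(-x_1)-a(x_1)$. If this polynomial has degree at most $1$, the solution lies on a plane in $W_f$. Otherwise it has degree at least $3$, and \eqref{eq:cyl} gives $R\ll N^{1/3}$, which is false.

\medskip
From now on Lemma \ref{lem:lines} applies, and so we may also ignore solutions on short lines.

\medskip\noindent\textbf{Case 3.} \emph{$d\ge4$.} This follows at once from Theorem \ref{thm:three}.

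\medskip\noindent\textbf{Case 4.} \emph{$d=3$ and $F$ is a multiple of the cube of a linear form.} We may suppose that
\[
f=a(x_1)+(bx_1+c)x_2+ex_2^2,\qquad\deg a=3,
\]
where $b$ and $e$ are not both zero. When $y_1=x_1$, equation \eqref{eq:eq} splits into linear factors and the solution lies on a plane. So suppose that $h=y_1-x_1\ne0$, and that $R\le\max(|x_1|,|y_1|)<2R$, where $R$ is a power of $2$. Since $y_1^3-x_1^3\ll N^2$, we have
\[
h\ll H=\min(R,N^2R^{-2})\le N^{2/3}.
\]
In particular there are $O(RH)=O(N^{4/3})$ pairs $x_1,y_1$.

If $e\ne0$, then $4ef=(2ex_2+bx_1+c)^2+a_1(x_1)$ with $a_1$ cubic. When $a_1(x_1)\ne a_1(y_1)$, the divisor bound gives $O(N^\varepsilon)$ choices for $x_2,y_2$. The quotient $(a_1(y_1)-a_1(x_1))/h$ has a definite leading form, so it vanishes for only $O(1)$ pairs, and each of these gives $O(N)$ solutions.

If $e=0$, put $\xi=bx_1+c$. The equation is linear in $x_2,y_2$, with coefficients $\xi$ and $-(\xi+bh)$, the larger of which is $\gg R$ in modulus. It has $O(1+N(\xi,bh)/R)$ solutions. For each $h$ the sum of $(\xi,bh)$ over $x_1$ is $O(RN^\varepsilon)$. The total is therefore $O(N^{4/3}+HN^{1+\varepsilon})$.

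On summing over $R$ we obtain $O(N^{5/3+\varepsilon})$ solutions in this case.

\medskip\noindent\textbf{Case 5.} \emph{$d=3$ and $F$ is not a multiple of the cube of a linear form.} Write
\[
\by-\bx=\bh=t\bv,
\]
where $t\ge1$ and $\bv\in\ZZ^2$ is primitive.

Suppose first that $|\bv|\ge N^{0.995}$, so that $t\ll N^{0.005}$. We have an identity
\[
f(\bx+\bh)-f(\bx)=h_1A_1+h_2A_2,
\]
where $A_1,A_2\in\ZZ[\bx,\bh]$ have degree at most $2$. At a solution $v_1A_1+v_2A_2=0$. Hence $A_1=v_2\mu$ and $A_2=-v_1\mu$ for an integer $\mu\ll N^2/|\bv|\le N^{1.005}$. Thus $(\bx,\bh,\mu)$ lies on the set $X_t\subset\CC^5$ defined by
\begin{equation}\label{eq:model}
tA_1-h_2\mu=0,\qquad tA_2+h_1\mu=0.
\end{equation}

We claim that $X_t$ is irreducible of dimension $3$ and degree $4$. Let $Q_1,Q_2$ be the leading forms in \eqref{eq:model}. Then
\[
h_1Q_1+h_2Q_2=t\big(F(\bx+\bh)-F(\bx)\big),
\]
which is non-zero and free of $\mu$. A common factor of $Q_1$ and $Q_2$ would thus be free of $\mu$, and would divide both $h_1$ and $h_2$. So there is none, and \eqref{eq:model} defines a complete intersection of degree $4$ in $\mathbb P^5$ with no component at infinity. Where $\bh=\mathbf 0$ the equations become $\nabla f(\bx)=\mathbf 0$, which defines a set of dimension at most $2$. Where $\bh\ne\mathbf 0$, elimination of $\mu$ identifies the scheme \eqref{eq:model} with the complement of the diagonal in $W_f$, which is reduced and irreducible. This proves the claim.

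Apply Theorem \ref{thm:three} to $X_t$ with $B\asymp N^{1.005}$. At a point with $\bh\ne\mathbf 0$ the value of $\mu$ is determined by $\bx$ and $\bh$. So a plane or line in $X_t$ through such a point projects to a plane or line in $W_f$. The lines of the theorem project to short lines, since $1.005\cdot0.325<0.33$. On summing over $t$ we are left with
\[
\ll N^{0.005+1.005\cdot1.981}\ll N^{1.996}
\]
solutions.

Now suppose that $|\bv|<N^{0.995}$. The number of pairs $\bv,t$ is $O(N^{1.995})$. With $\bm=\bx+\frac12t\bv$, equation \eqref{eq:eq} becomes
\begin{equation}\label{eq:conic}
\partial_{\bv}f(\bm)+\tfrac14t^2F(\bv)=0.
\end{equation}
The discriminant $H(\bv)$ of the quadratic form $\partial_{\bv}F$ is a constant multiple of the Hessian of $F$, which in the present case is not identically zero. So $F(\bv)H(\bv)=0$ for only $O(1)$ vectors $\bv$. The corresponding solutions lie on $O(1)$ hyperplane sections of $W_f$. By Lemma \ref{lem:pila}, the components of these which are not planes contribute $O(N^{3/2+\varepsilon})$.

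For any other $\bv$ we can write \eqref{eq:conic} as
\[
\partial_{\bv}F(\bm-\bm_{\bv})=c_{\bv}-\tfrac14t^2F(\bv),
\]
with $\bm_{\bv}$ and $c_{\bv}$ rational and independent of $t$. When the right side is non-zero, Lemma \ref{lem:conic} gives $O(N^\varepsilon)$ choices for $\bx$, and so $O(N^{1.995+\varepsilon})$ solutions in all.

For each $\bv$ the right side vanishes for at most one $t$. The conic is then a pair of lines. If they are irrational there is at most one $\bx$, which is acceptable. Otherwise each has a primitive direction $\bw\in\ZZ^2$ with
\[
\bv\cdot\nabla F(\bw)=0,
\]
and gives $O(1+N/|\bw|)$ solutions, lying on a line in $W_f$ of direction $(\bw,\bw)$. If $\nabla F(\bw)=\mathbf 0$, then $\bw$ is one of $O(1)$ vectors and that line is short. If not, $\bw$ determines $\pm\bv$. Thus there are $O(N^{1.99})$ vectors $\bw$ to consider, each arising $O(1)$ times. The sum of $1/|\bw|$ over $M$ distinct non-zero points of $\ZZ^2$ is $O(M^{1/2})$, so the total is $O(N^{1.995})$. This completes the proof.

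\section{Proof of Theorem \ref{thm:asym}}

\noindent We pass from equal values to distinct values in the manner of \cite{HB} and \cite{SX}. Let $\Omega=\ZZ^2\cap N\mathcal A$, and let $r(\bx)$ be the number of $\by\in\Omega$ with $f(\by)=f(\bx)$. Then
\[
\card f(\Omega)=\sum_{\bx\in\Omega}\frac1{r(\bx)}.
\]
For a finite set $\Gamma$ of invertible rational affine maps containing the identity, put $r_\Gamma(\bx)=\card\{\gamma\in\Gamma:\gamma\bx\in\Omega\}$. The condition $\gamma\bx\in\ZZ^2$ depends only on the class of $\bx$ to a fixed modulus. Apart from $O(N)$ points, the condition $\gamma\bx\in N\mathcal A$ is equivalent to $\gamma_0\bx\in N\mathcal A$, where $\gamma_0$ is the linear part of $\gamma$. On counting points of residue classes in dilates of finitely many semi-algebraic sets, we obtain
\begin{equation}\label{eq:gam}
\sum_{\bx\in\Omega}\frac1{r_\Gamma(\bx)}=C_\Gamma N^2+O_\Gamma(N),\qquad C_\Gamma\ge\frac{\operatorname{area}\mathcal A}{\card\Gamma}.
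\end{equation}

Suppose that $f$ is not a monomial, and let $\Gamma$ consist of the rational elements of the finite group $\Aut f$. Discard those $\bx$ which lie on a line where $f$ is constant, those at which two elements of $\Aut f$ agree, and those which an irrational element of $\Aut f$ sends to a rational point. All of these lie on $O(1)$ lines. By Theorem \ref{thm:pauc} and Lemma \ref{lem:planes}, we have $r(\bx)=r_\Gamma(\bx)$ for all but $O(N^{2-1/250})$ of the remaining $\bx$. The assertions now follow from \eqref{eq:gam}.

Now let $f$ be given by \eqref{eq:mono}. The number $c'$ is rational, being the only value with a reducible fibre. Since $a\ne b$, we may take $\ell_1$ and $\ell_2$ to have integer coefficients. As $(a,b)=1$, any solution of \eqref{eq:eq} in $\Omega^2$ with $\ell_1(\bx)\ell_2(\bx)\ne0$ satisfies
\[
\ell_1(\by)=\tau^b\ell_1(\bx),\qquad\ell_2(\by)=\tau^{-a}\ell_2(\bx)
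\]
for a unique non-zero rational $\tau$. Denote this affine map by $\gamma_\tau$. If $\tau=\rho/\sigma$ in lowest terms, then $\rho^a\mid\ell_2(\bx)$.

Let $0<\eta<1$. Discard those $\bx$ for which $\ell_1(\bx)=0$, or $|\ell_2(\bx)|<\eta N$, or $\ell_2(\bx)$ is divisible by the square of an integer exceeding $1/\eta$. There are $O(\eta N^2+N)$ of them. Since $a\ge2$, for the rest we have $|\rho|\le1/\eta$ and
\[
|\sigma|^a=|\rho|^a\,|\ell_2(\by)/\ell_2(\bx)|\ll\eta^{-a-1}.
\]
So for these $\bx$ we have $r(\bx)=r_\Gamma(\bx)$, where $\Gamma=\Gamma(\eta)$ is a finite set of maps $\gamma_\tau$ independent of $N$. By \eqref{eq:gam},
\[
\card f(\Omega)=C_{\Gamma(\eta)}N^2+O(\eta N^2)+O_\eta(N).
\]
On letting $\eta\to0$ we see that $N^{-2}\card f(\Omega)$ converges. The limit is positive, because for a small fixed $\eta$ at least half of the points of $\Omega$ have $r(\bx)\le\card\Gamma(\eta)$.

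\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor}}

\noindent Since $M_g(N)/\deg\phi\le M_f(N)\le M_g(N)$, we may suppose in Theorem \ref{thm:main} that $f=g$. When $\deg g\ge3$ we apply Theorem \ref{thm:asym} with $\mathcal A=(0,1]^2$. When $g$ is linear, $M_g(N)\ll N$.

Suppose that $g$ is quadratic and that its leading form $G$ has non-zero discriminant. After completing the square and clearing denominators, we see that $M_g(N)$ is at most the number of values of $G$ at integer points of size $O(N)$. This is $o(N^2)$, by Erd\H{o}s \cite{Er} if the discriminant is a square and by Bernays \cite{Be} if it is not.

If the discriminant is zero, then a unimodular substitution gives
\[
g=\alpha x_1^2+\beta x_1+\gamma x_2+\delta,
\]
and $\alpha\gamma\ne0$ because $g$ is non-composite. For some $\kappa_0>0$ and every small $\kappa>0$, the transformed box contains a square of side $\kappa N$, with sides parallel to the axes, on which $|x_1|\ge\kappa_0N$. If $\bx\ne\by$ are integer points of this square with $g(\bx)=g(\by)$, then $x_1\ne y_1$ and
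\[
|\alpha(x_1+y_1)+\beta|\le|\gamma|\kappa N.
\]
This is impossible when $\kappa$ is small. So $g$ is injective on these points, and $M_g(N)\gg N^2$. Theorem \ref{thm:main} follows.

For the lower bound in Corollary \ref{cor}, take $N$ to be a small multiple of $Z^{1/d}$ in Theorem \ref{thm:main}. If $F$ is positive definite, then $f$ is not a monomial. Put $\mathcal A=\{\bx:F(\bx)\le1\}$ and $N=Z^{1/d}$. For a suitable constant $C_0$, the set $\{\bx:|f(\bx)|\le Z\}$ lies between $(N-C_0)\mathcal A$ and $(N+C_0)\mathcal A$. The asymptotic formula therefore follows from Theorem \ref{thm:asym}.

\begin{thebibliography}{99}

\bibitem{Be} P. Bernays, \emph{\"Uber die Darstellung von positiven, ganzen Zahlen durch die primitiven, bin\"aren quadratischen Formen einer nicht-quadratischen Diskriminante}, Dissertation, G\"ottingen, 1912.

\bibitem{BDN} A. Bodin, P. D\`ebes and S. Najib, Indecomposable polynomials and their spectrum, Acta Arith. 139 (2009), 79--100.

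\bibitem{BP} E. Bombieri and J. Pila, The number of integral points on arcs and ovals, Duke Math. J. 59 (1989), 337--357.

\bibitem{Br1} T. D. Browning, Equal sums of like polynomials, Bull. London Math. Soc. 37 (2005), 801--808.

\bibitem{Br2} T. D. Browning, The polynomial sieve and equal sums of like polynomials, Int. Math. Res. Not. (2015), 1987--2019.

\bibitem{BH} T. D. Browning and D. R. Heath-Brown, The density of rational points on non-singular hypersurfaces, I, Bull. London Math. Soc. 38 (2006), 401--410.

\bibitem{BHS} T. D. Browning, D. R. Heath-Brown and P. Salberger, Counting rational points on algebraic varieties, Duke Math. J. 132 (2006), 545--578.

\bibitem{Er} P. Erd\H{o}s, Some remarks on number theory, Riveon Lematematika 9 (1955), 45--48.

\bibitem{EM} P. Erd\H{o}s and K. Mahler, On the number of integers which can be represented by a binary form, J. London Math. Soc. 13 (1938), 134--139.

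\bibitem{Fo} K. Ford, The distribution of integers with a divisor in a given interval, Ann. of Math. 168 (2008), 367--433.

\bibitem{HB} D. R. Heath-Brown, The density of rational points on curves and surfaces, Ann. of Math. 155 (2002), 553--595.

\bibitem{Ho} C. Hooley, On binary cubic forms, J. Reine Angew. Math. 226 (1967), 30--87.

\bibitem{KV} J. M. Kowalski and R. C. Vaughan, Squarefree density of polynomials, arXiv:2309.10189.

\bibitem{Pi} J. Pila, Density of integral and rational points on varieties, Ast\'erisque 228 (1995), 183--187.

\bibitem{Po} C. Pohoata, Split primes and the Elekes--R\'onyai problem, arXiv:2606.13619.

\bibitem{Ro} E. Rogora, Varieties with many lines, Manuscripta Math. 82 (1994), 207--226.

\bibitem{Sa1} P. Salberger, Uniform bounds for rational points on cubic hypersurfaces, in \emph{Arithmetic and Geometry}, London Math. Soc. Lecture Note Ser. 420, Cambridge University Press, 2015.

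\bibitem{Sa2} P. Salberger, Counting rational points on projective varieties, Proc. London Math. Soc. 126 (2023), 1092--1133.

\bibitem{Se} B. Segre, Sulle $V_n$ contenenti pi\`u di $\infty^{n-k}$ $S_k$, I, II, Atti Accad. Naz. Lincei Rend. (8) 5 (1948).

\bibitem{SX} C. L. Stewart and S. Y. Xiao, On the representation of integers by binary forms, Math. Ann. 375 (2019), 133--163.

\bibitem{Wo} T. D. Wooley, Sums and differences of two cubic polynomials, Monatsh. Math. 129 (2000), 159--169.

\end{thebibliography}

\end{document}
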